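# Mixing without damping for the randomly forced nonlinear wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing wave equation $\partial_t^2u-\Delta u+|u|^{p-1}u=\eta$ on $\mathbb R^3$, $3<p<5$, with no damping term. The random force $\eta$ is bounded, of arbitrary size, and may be finite-dimensional and compactly supported. If it excites sufficiently many modes, there is exactly one invariant measure satisfying a radiation condition, and it attracts the law of every finite-energy solution. For localized data the rate of convergence is $t^{2-p}$, which is optimal. The proof rests on a fading-memory estimate for large forced solutions and on a finite-dimensional stabilization property.

## 1. Introduction

A randomly forced system can reach a statistical equilibrium only if it gets rid of the energy that it receives. In the ergodic theory of dispersive equations this is the task of a damping term, and a recurring question is how weak that term may be. Chen, Xiang, Zhang and Zhao [CXZZ1] proved exponential mixing for the nonlinear Schrödinger (NLS) equation on the circle with damping on an arbitrarily small interval. For wave equations with localized damping, see [LWXZZ].

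This paper shows that in open space the damping can be removed altogether. We consider

$$\partial_t^2u-\Delta u+g(u)=\eta(t,x),\qquad g(u)=|u|^{p-1}u,\quad x\in\mathbb R^3,\quad 3<p<5. \tag{1.1}$$

The left-hand side is Hamiltonian and time-reversible. Energy can leave a bounded region only by being radiated, and we prove that this suffices for mixing, however strong the noise is.

### 1.1. Setup and main theorem

Put $\langle x\rangle=1+|x|$ and $Q=(0,1)\times\mathbb R^3$. Let $\mathcal Z=L^2(Q,\langle x\rangle^8dx\,dt)$ and $\|f\|_*=\operatorname{ess\,sup}\langle x\rangle^6|f|$, the supremum being over all variables of $f$.

**(S1)** (Profiles) The functions $e_j$, $j\ge1$, on $Q$ are linearly independent, satisfy $\|e_j\|_*<\infty$, and span a dense subspace of $\mathcal Z$.

**(S2)** (Noise) For $n<t<n+1$,
$$\eta(t,x)=\eta_n(t-n,x),\qquad \eta_n=\sum_{j\ge1}b_j\xi_j^ne_j .$$
Here $b_j\ge0$ and the $\xi^n_j$ are independent. The density $\varrho_j$ of $\xi_j^n$ is Lipschitz on $\mathbb R$, supported in $[-1,1]$, and positive at $0$.

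The state $\mathbf u=(u,\partial_tu)$ evolves in $\mathcal H=H^1_{loc}\times L^2_{loc}$, and $\mathbf u(n)$ is a Feller Markov chain there. Uniqueness requires a condition at infinity: already for $\eta=0$, every periodic solution of $\ddot u+g(u)=0$ carries an invariant measure. In polar coordinates $(r,\vartheta)$, set $\psi=ru$, $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$, and

$$\mathcal V=\mathcal V_1+\mathcal V_2=\frac{|\nabla_\vartheta\psi|^2}{2r^2}+\frac{|\psi|^{p+1}}{(p+1)r^{p-1}},$$
$$\mathcal E_R(\mathbf u)=\int_0^R\!\!\int_{S^2}\Big[\langle r\rangle^2\big((L\psi)^2+\mathcal V\big)+\langle r\rangle^{-1}(\underline L\psi)^2\Big]d\vartheta\,dr .$$

The states satisfying the *radiation condition* form the set
$$\mathcal X=\{\mathbf u\in\mathcal H:\ \mathcal E_R(\mathbf u)=o(R^2)\text{ as }R\to\infty\}.$$
The condition allows infinite outgoing energy. By Hardy's inequality, $\mathcal X$ contains the energy space $(\dot H^1\cap L^{p+1})\times L^2$.

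A solution on $\mathbb R\times\mathbb R^3$ with a deterministic force $f$ is called *outgoing* if $\|f\|_*<\infty$ and $T^{-2}\mathcal E_{2T}(\mathbf u(-T))\to0$ as $T\to\infty$. Let $\mathcal Y_M$ be the set of states $\mathbf u(0)$ of outgoing solutions with $\|f\|_*\le M$. Any $u\in C_c^\infty(\mathbb R^{1+3})$ is outgoing for the force that it defines. Hence all data in $C_c^\infty\times C_c^\infty$ belong to some $\mathcal Y_M$.

**Main Theorem.** *Let $3<p<5$ and $M>0$, and assume (S1). There is an integer $N$, depending only on $p$, $M$ and $\{e_j\}$, such that the following holds for every noise (S2) with*
$$\sum_jb_j\|e_j\|_*\le M,\qquad b_j\ne0\ \text{ for } j\le N. \tag{1.2}$$

1. *The chain $\mathbf u(n)$ has a unique invariant measure $\mu$ with $\mu(\mathcal X)=1$. Its support is compact in $\mathcal H$ and contained in $\mathcal Y_M$. For every $\mathbf u(0)\in\mathcal X$, the law $\mathscr D(\mathbf u(n))$ converges weakly to $\mu$.*

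2. *For all $M'\ge M$ and $R\ge1$ there is $C>0$ such that*
$$\|\mathscr D(\mathbf u(n))-\mu\|_R^*\le Cn^{2-p},\qquad \mathbf u(0)\in\mathcal Y_{M'},\quad n\ge1,$$
*where $\|\cdot\|_R^*$ is the dual-Lipschitz distance over $H^1(B_R)\times L^2(B_R)$.*

*The rate is optimal: for suitable $M$, profiles and noise satisfying these assumptions, the solution with $\mathbf u(0)=0$ obeys $\|\mathscr D(\mathbf u(n))-\mu\|_1^*\ge cn^{2-p}$ for some $c>0$ and all large $n$.*

We know of no earlier mixing theorem for a randomly forced nonlinear wave or Schrödinger equation without damping.

**Remark 1.1.** One may take $e_j\in C_c^\infty(Q)$ and $b_j=0$ for $j>N$. The noise is then smooth, compactly supported in space, and finite-dimensional on each period. The nonzero $b_j$ may be as small as one likes.

**Remark 1.2.** The noise must act throughout a ball whose radius depends on $M$. We do not treat noise confined to an arbitrarily small set, the endpoints $p=3,5$, or the undamped NLS.

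### 1.2. Prior works

**Compact domains.** Debussche and Odasso [DO] proved polynomial mixing for the damped NLS, and Martirosyan [Ma] proved exponential mixing for damped waves. Localized damping is treated for the wave, NLS and KdV equations in [LWXZZ, CXZZ1, CXZZ2]. These papers combine asymptotic compactness with Shirikyan's control approach [Sh]. Highly degenerate noise is handled in [CXZ, LL, LLS].

**Unbounded domains.** Kim [Ki] constructed invariant measures for damped waves on $\mathbb R^3$. Nersesyan [Ne] proved mixing for the Navier–Stokes system in unbounded domains, and Nersesyan and Pan [NP] did so for the damped NLS on the line. The inviscid Burgers equation [EKMS] has no damping term, but it dissipates energy in shocks.

**Radiation and decay.** Relaxation by radiation is known for finite-dimensional systems coupled to a linear field [JP]. For the unforced equation (1.1), pointwise bounds have been derived from the flux through light cones since Jörgens [Jör]; see [BS] and especially Yang [Ya]. Section 2 uses that idea, together with the $r$-weighted multipliers of Dafermos and Rodnianski [DR]. The known bounds depend on a weighted total energy, which a persistent force does not keep bounded.

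### 1.3. Difficulties and the strategy

We follow the division of [LWXZZ, CXZZ1] into asymptotic compactness, irreducibility and coupling. Their abstract criterion yields an exponential rate, so it cannot apply here.

**Asymptotic compactness and irreducibility.** The energy identity has no dissipative term. We use multipliers that decay towards the past and still have a nonnegative bulk term. They bound $\langle x\rangle|u|$ in terms of the force, with little weight on its remote past. In particular, a long period of small noise makes the solution locally small.

**Control.** The difference of two solutions solves a wave equation with a large time-dependent potential. Even nonnegative, compactly supported potentials can cause exponential growth [CPR]. As in Foiaş–Prodi estimates [FP], we cancel finitely many modes of the potential term in a large ball. What remains is a weak echo from the far field.

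**Coupling.** The echo of the whole past has size $t^{2-p}$. This is summable exactly when $p>3$, so a coupling attempt succeeds forever with positive probability. A renewal argument like the one for chains with long memory [BFG] preserves the exponent.

### 1.4. Organization of the paper

Section 2 contains the bounds for forced solutions, and Section 3 the control property. The Main Theorem is proved in Section 4. The Appendix recalls the Cauchy theory.

### 1.5. A guide to notations

We write $B(x,R)$ for a ball, $B_R=B(0,R)$, $\mathcal H_R=H^1(B_R)\times L^2(B_R)$ and $I_n=(n,n+1)$.

Let $\mathcal E_R^0$ be $\mathcal E_R$ without $\mathcal V_2$. From $\int_0^R\psi_r^2dr=\int_0^Rr^2u_r^2dr+Ru(R)^2$ we see that $(\mathcal E^0_R)^{1/2}$ is an equivalent norm on $\mathcal H_R$. For $R\ge1$, the usual energy in $B_R$ is at most $CR\,\mathcal E_R$.

The retarded solution operator is
$$GF(t,x)=\int_{\mathbb R^3}\frac{F(t-|x-y|,y)}{4\pi|x-y|}\,dy .$$
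It satisfies $G\langle x\rangle^{-k}\le C\langle x\rangle^{-1}$ for $k>3$. On a cone with vertex $(t_0,x_0)$ we write $r_0=|x_0|$, $r=|y|$ and $\rho=|y-x_0|$. For functions of $(r,\rho)$,
$$dy=2\pi r_0^{-1}r\rho\,dr\,d\rho,\qquad |r-r_0|\le\rho\le r+r_0. \tag{1.3}$$

The set $\mathcal K=\{\sum b_j\xi_je_j:|\xi_j|\le1\}$ is compact for $\|\cdot\|_*$. A force $f$ is *admissible* if all its blocks $f_n=f(n+\cdot)|_Q$ lie in $\mathcal K$. Constants may always depend on $p$. Pointwise inequalities hold almost everywhere.

## 2. Fading memory and asymptotic compactness

This section concerns the deterministic equation
$$\partial_t^2u-\Delta u+g(u)=f. \tag{2.1}$$

**Theorem 2.1** (Fading memory). *There are $\delta,C>0$ and $K>1$, depending only on $p$, such that every outgoing solution satisfies $u=G(f-g(u))$ and, for each $t_*\in\mathbb R$,*
$$\langle x\rangle|u(t,x)|\le C(A+A^K)\quad\text{for }t\le t_*,\qquad A=\operatorname*{ess\,sup}_{s\le t_*}\ \langle t-|x|-s\rangle^{-\delta}\|f(s)\|_* .$$

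**Proposition 2.2** (Asymptotic compactness). *Let $u_k$ be solutions with admissible forces. Suppose that $T_k\to\infty$ and $T_k^{-2}\mathcal E_{2T_k}(\mathbf u_k(-T_k))\to0$. Then a subsequence of $\mathbf u_k(0)$ converges in $\mathcal H$ to a point of $\mathcal Y_M$.*

### 2.1. Scheme of proof

One multiplier identity is used with two weights. The first bounds $\mathcal E_R$, and the second bounds the potential energy on backward light cones. Inserted into the integral equation, the latter bound gives a *sublinear* inequality for $\sup\langle x\rangle|u|$. This is why no smallness is needed.

### 2.2. A multiplier identity

We compute with $C^2$ solutions. Each estimate is first obtained on a bounded region, with $f$ entering through an $L^2$ norm. Proposition A.1 and Fatou's lemma then extend it to all solutions; for integrals over cones, it holds for almost every vertex.

The function $\psi$ solves $L\underline L\psi-r^{-2}\Delta_\vartheta\psi+r^{1-p}g(\psi)=rf$. Let $a\ge\underline a\ge0$ be smooth functions of $(t,r)$ that agree at $r=0$, and let $X=aL+\underline a\,\underline L$. Multiplication by $X\psi$ gives
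$$\underline L\Big(\frac a2(L\psi)^2+\underline a\mathcal V\Big)+L\Big(\frac{\underline a}2(\underline L\psi)^2+a\mathcal V\Big)-\frac{\operatorname{div}_\vartheta(X\psi\,\nabla_\vartheta\psi)}{r^2}+\mathcal B=rfX\psi,$$
where
$$\mathcal B=-\frac{\underline La}2(L\psi)^2-\frac{L\underline a}2(\underline L\psi)^2+\Big(\frac{2(a-\underline a)}r-La-\underline L\,\underline a\Big)\mathcal V+(p-3)\frac{a-\underline a}r\mathcal V_2 .$$

Integrate with respect to $dt\,dr\,d\vartheta$ over a bounded region $\mathcal D=\{t_1\le t\le h(x)\}$ with $|\nabla h|\le1$. The axis contributes nothing, since $a=\underline a$ and $\psi_t=0$ there. Thus
$$\int_{t=h}\mathcal J_h+\int_{\mathcal D}\mathcal B=\int_{t=t_1}\mathcal J_0+\int_{\mathcal D}rfX\psi. \tag{2.2}$$
Here, with $Z=r^{-2}\nabla_\vartheta h\cdot\nabla_\vartheta\psi$,
$$\mathcal J_h=a\Big[\tfrac{1+h_r}2(L\psi)^2+(1-h_r)\mathcal V+ZL\psi\Big]+\underline a\Big[\tfrac{1-h_r}2(\underline L\psi)^2+(1+h_r)\mathcal V+Z\underline L\psi\Big].$$
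Since $Z^2\le2(1-h_r^2)\mathcal V_1$,
$$\mathcal J_h\,dr\,d\vartheta\ge\big[a(1-h_r)+\underline a(1+h_r)\big]\frac{|u|^{p+1}}{p+1}\,dx. \tag{2.3}$$

Our basic choice is $a=\langle r\rangle^2\varphi$ and $\underline a=\langle r\rangle^{-1}\varphi$, with $\varphi>0$. Then $\mathcal J_0$ lies between $\varphi/2$ and $2\varphi$ times the integrand of $\mathcal E_R$. Using
$$\tfrac2r\big(\langle r\rangle^2-\langle r\rangle^{-1}\big)-2\langle r\rangle-\langle r\rangle^{-2}=2+2\langle r\rangle^{-1}-\langle r\rangle^{-2}\ge2,$$
we obtain
$$\begin{aligned}\mathcal B\ge{}&\tfrac12\big(2\langle r\rangle\varphi-\langle r\rangle^2\underline L\varphi\big)(L\psi)^2+\tfrac12\big(\langle r\rangle^{-2}\varphi-\langle r\rangle^{-1}L\varphi\big)(\underline L\psi)^2\\&+\big(2\varphi-\langle r\rangle^2L\varphi-\langle r\rangle^{-1}\underline L\varphi\big)\mathcal V .\end{aligned}\tag{2.4}$$

### 2.3. Energy and flux estimates

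**Lemma 2.3.** *For $R\ge1$ and $T\ge0$, every solution of (2.1) satisfies*
$$\mathcal E_R(\mathbf u(t_0))\le\frac{CR^2}{(R+T)^2}\,\mathcal E_{R+T}(\mathbf u(t_0-T))+CR\operatorname*{ess\,sup}_{t_0-T<s<t_0}\|f(s)\|_*^2 .$$
*The same holds for the linear wave equation with $\mathcal E^0$ in place of $\mathcal E$.*

*Proof.* Take $\mathcal D=\{t_0-T\le t\le t_0,\ r\le R+t_0-t\}$ and $\varphi=W^{-2}$, where $W=R+4+t_0-t+r$. In $\mathcal D$ we have $W\ge2r+4$. Hence $L\varphi=0$ and $\underline L\varphi=4\varphi/W\le2\varphi/(2+r)$. By (2.4) and Young's inequality,
$$\mathcal B\ge\tfrac\varphi2\big((L\psi)^2+\langle r\rangle^{-2}(\underline L\psi)^2\big),\qquad |rfX\psi|\le\mathcal B+\varphi\langle r\rangle^4r^2f^2 .$$
The lateral flux is nonnegative by (2.3). Moreover, $\varphi\ge(6R)^{-2}$ on the top, $\varphi\le(R+T)^{-2}$ on the bottom, and $\int\sup_r\varphi\,dt\le1/R$. Now use (2.2). The linear case is the same with $\mathcal V_2$ omitted. ∎

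It follows that $\mathcal X$ is invariant. Letting $T\to\infty$, we also find that outgoing solutions satisfy
$$\mathcal E_R(\mathbf u(t))\le CR\|f\|_*^2,\qquad t\in\mathbb R,\ R\ge1. \tag{2.5}$$
So time translates of outgoing solutions are outgoing, and $\mathcal Y_{M'}\subset\mathcal X$. For $M'\ge M$, the set $\mathcal Y_{M'}$ is invariant under admissible forces.

Fix $0<\varepsilon\le1/4$. On the backward cone with vertex $(t_0,x_0)$ define
$$\sigma=r+\rho-r_0\in[0,2r],\qquad w=\langle r\rangle^{-\varepsilon}\Big(1+\sigma\frac{r+r_0}\rho\Big)\ge\langle r\rangle^{-\varepsilon}\langle\sigma\rangle .$$

**Lemma 2.4** (Flux estimate). *Every outgoing solution satisfies*
$$\mathcal F(t_0,x_0):=\int_{\mathbb R^3}w\,|u(t_0-\rho,y)|^{p+1}dy\le C\int_{-\infty}^{t_0}\langle t_0-r_0-s\rangle^{-1-\varepsilon}\|f(s)\|_*^2\,ds .$$

*Proof.* Take $h=t_0-\rho$, and extend $\sigma$ to the solid cone by $\sigma=t_0-r_0-t+r\ge0$. Put
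$$W=\langle r\rangle+\sigma/4,\qquad\varphi=W^{-1-\varepsilon},\qquad\chi=\langle r\rangle^{-\varepsilon}e^{-\sigma}.$$
Since $LW=1$ and $\underline LW=-3/2$, we have $L\varphi\le-\varphi/W$ and $\underline L\varphi\le\frac{15}8\varphi/\langle r\rangle$. For the basic multiplier, (2.4) gives
$$\mathcal B\ge\tfrac1{16}\langle r\rangle\varphi(L\psi)^2+\tfrac12\langle r\rangle^{-2}\varphi(\underline L\psi)^2+\langle r\rangle^2W^{-1}\varphi\,\mathcal V. \tag{2.6}$$

Now add $c_0\chi$ to both $a$ and $\underline a$. As $L\chi\le0$ and $\underline L\chi\le3\chi$, this lowers $\mathcal B$ by at most $3c_0\chi((L\psi)^2+\mathcal V)$. From $\langle r\rangle\le W\le\langle r\rangle\langle\sigma\rangle$ we get
$$\chi\le C\langle r\rangle^2W^{-1}\varphi\le C\langle r\rangle\varphi .$$
For a small absolute constant $c_0$, the new bulk term is therefore at least half the right-hand side of (2.6). Consequently
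$$|rfX\psi|\le\mathcal B+C\varphi\langle r\rangle^4r^2f^2 .$$
Since $4W\ge\langle t_0-r_0-t\rangle$, the integral of the last term is bounded by the right-hand side of the lemma.

On the bottom $t=t_0-T$, with $T\ge2\langle r_0\rangle$, we have $r\le2T$ and $\sigma\ge T/2+r$. The bottom term is thus at most $CT^{-1-\varepsilon}\mathcal E_{2T}(\mathbf u(t_0-T))$. It tends to zero by (2.5).

On the cone itself, $W\le\frac32\langle r\rangle$ and
$$r(1-h_r)=\frac{(r+\rho)^2-r_0^2}{2\rho}\ge\sigma\frac{r+r_0}{2\rho}.$$
The bracket in (2.3) is at least $\langle r\rangle^2\varphi(1-h_r)+2c_0\chi$. This is at least $cw$, because $r+r_0\ge\rho$ and $\sigma+e^{-\sigma}\ge1$. ∎

### 2.4. Completing the proof of Theorem 2.1

Since $3<p<5$, we can fix $\theta\in(0,1)$ close to $1$, and then $\varepsilon\in(0,1/4]$, so that
$$q:=\frac{p+1}{1+\theta}\in(2,3),\qquad\beta:=q\theta-2q\varepsilon>2,\qquad p\varepsilon\le p-3 .$$
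Write $U=\langle x\rangle|u|$. In the next lemma, $u$ and $U$ are evaluated at $(t_0-\rho,y)$.

**Lemma 2.5.** *For every measurable $E\subset\mathbb R^3$,*
$$\int_E\frac{|u|^p}\rho\,dy\le\frac{C\mathcal F^{1-1/q}}{\langle r_0\rangle}\operatorname*{ess\,sup}_{y\in E}\ \langle y\rangle^{-\varepsilon}U^\theta. \tag{2.7}$$
*Moreover,*
$$\int_{r\ge3\langle r_0\rangle}\frac{|u|^p}\rho\,dy\le\frac{C\mathcal F^{p/(p+1)}}{\langle r_0\rangle}. \tag{2.8}$$

*Proof.* We have $p-\theta=(p+1)(1-1/q)$. By Hölder's inequality, (2.7) follows from
$$\int\Big(1+\sigma\frac{r+r_0}\rho\Big)^{1-q}\rho^{-q}\langle r\rangle^{-\beta}dy\le C\langle r_0\rangle^{-q}.$$
For $r_0\le1$ this holds because $q<3<q+\beta$. For $r_0\ge1$ we use (1.3). The part $\rho\ge r_0/2$ is at most
$$Cr_0^{-q}\int_0^\infty\!\!\int_0^\infty\langle\sigma\rangle^{1-q}\,r\langle r\rangle^{-\beta}d\sigma\,dr\le Cr_0^{-q}.$$
Where $\rho\le r_0/2$, the radius $r$ is comparable to $r_0$. This part is at most
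$$Cr_0^{-\beta}\int_0^{r_0}\rho^{1-q}\int_0^\infty(1+\sigma r_0/\rho)^{1-q}d\sigma\,d\rho\le Cr_0^{2-\beta-q}\le Cr_0^{-q}.$$

For $r\ge3\langle r_0\rangle$ we have $\sigma\ge r$ and $\rho\ge2r/3$. The integral of $w^{-p}\rho^{-p-1}$ over this region is thus at most $C\langle r_0\rangle^{2-2p+p\varepsilon}\le C\langle r_0\rangle^{-p-1}$. Hölder's inequality gives (2.8). ∎

*Proof of Theorem 2.1.* In Steps 1–3 the constants may depend on $\|f\|_*$. Lemma 2.4 gives $\mathcal F\le C$.

*Step 1: the integral equation.* By (2.8), $G(|f|+|u|^p)$ is locally integrable. For $t>-T$ we have
$$u=z_T+G\big(1_{t>-T}(f-g(u))\big),$$
where $z_T$ is the free wave with data $\mathbf u(-T)$. By the linear case of Lemma 2.3 and (2.5), $z_T\to0$ in $L^2_{loc}$. Hence $u=G(f-g(u))$.

*Step 2: polynomial growth.* By (2.5), the energy in $B(x,1)$ is at most $C\langle x\rangle^2$ at all times. The usual energy inequality, in both time directions, gives
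$$\int_{\rho\le1}|u(t_0\pm\rho,y)|^{p+1}dy\le C\langle x_0\rangle^2 .$$
With $\gamma=(5-p)/(p+1)$, Hölder's inequality yields
$$\int_{\rho\le\ell}\frac{|u(t_0\pm\rho,y)|^{p-1}}\rho\,dy\le C\langle x_0\rangle^2\ell^\gamma,\qquad\ell\le1. \tag{2.9}$$

Put $\ell(x)=\ell_0\langle x\rangle^{-2/\gamma}$, $\alpha=1+2/\gamma$, and
$$\Lambda v(t_0,x_0)=\int_{\rho\le\ell(x_0)}\frac{(|u|^{p-1}v)(t_0-\rho,y)}{4\pi\rho}\,dy .$$
In this integral $\langle y\rangle$ and $\langle x_0\rangle$ are comparable. Fix $\ell_0$ small. Then (2.9) with the minus sign gives $\Lambda\langle x\rangle^\alpha\le\frac12\langle x\rangle^\alpha$. With the plus sign and Fubini's theorem, it shows that $\Lambda$ has norm at most $1/2$ on $L^1(\nu)$, where $d\nu=|u|^{p-1}e^{-|t|-|x|}dx\,dt$.

On the rest of the cone, $w\ge\langle y\rangle^{-\varepsilon}$ gives
$$\int_{\rho\ge\ell(x_0)}\frac{|u|^p}\rho\,dy\le C\Big(\int_{\rho\ge\ell(x_0)}\langle y\rangle^{p\varepsilon}\rho^{-p-1}dy\Big)^{\frac1{p+1}}\le\frac{C\langle x_0\rangle}{\ell(x_0)} .$$
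Thus $|u|\le C_1\langle x\rangle^\alpha+\Lambda|u|$. The function $v=(|u|-2C_1\langle x\rangle^\alpha)_+$ lies in $L^1(\nu)$ and satisfies $v\le\Lambda v$. So $v=0$ $\nu$-almost everywhere. Since $v$ also vanishes where $u=0$, we get $|u|\le2C_1\langle x\rangle^\alpha$.

*Step 3: boundedness.* Suppose $U\le C\langle x\rangle^k$. Then (2.7) with $E=\{r\le3\langle r_0\rangle\}$, together with (2.8), gives $U\le C\langle x\rangle^{(\theta k-\varepsilon)_+}$. After finitely many iterations, $U$ is bounded.

*Step 4: the estimate.* Set $\delta=(1-\theta)\varepsilon/2$. For $\tau_*\in\mathbb Z$, let $\lambda(t,x)=\langle\tau_*-t+|x|\rangle$ and
$$A_*=\operatorname*{ess\,sup}_{s\le t_*}\langle\tau_*-s\rangle^{-\delta}\|f(s)\|_*,\qquad U_*=\operatorname*{ess\,sup}_{t\le t_*,\ x}\lambda^{-\varepsilon}U<\infty .$$
Take a vertex with $t_0\le t_*$ and write $\lambda_0=\lambda(t_0,x_0)$. For $s\le t_0$,
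$$\|f(s)\|_*\le A_*\lambda_0^\delta\langle t_0-r_0-s\rangle^\delta .$$
Since $2\delta<\varepsilon$, Lemma 2.4 gives $\mathcal F\le CA_*^2\lambda_0^{2\delta}$. Since $|\rho-r_0|\le r$, we also have $\langle x_0\rangle|Gf(t_0,x_0)|\le CA_*\lambda_0^\delta$.

On the cone, $\lambda\le\lambda_0\langle\sigma\rangle\le2\lambda_0\langle y\rangle$. So (2.7) with $E=\mathbb R^3$ yields
$$U(t_0,x_0)\le CA_*\lambda_0^\delta+CA_*^{2-2/q}\lambda_0^{2\delta+\theta\varepsilon}U_*^\theta .$$
As $2\delta+\theta\varepsilon=\varepsilon$, this implies $U_*\le CA_*+CA_*^{2-2/q}U_*^\theta$. Hence $U_*\le C(A_*+A_*^K)$ with $K=(2-2/q)/(1-\theta)$. Finally, take for $\tau_*$ an integer nearest to $t-|x|$. ∎

### 2.5. Proof of Proposition 2.2

Lemma 2.3 gives $\limsup_k\mathcal E_R(\mathbf u_k(t))\le CM^2R$ for all $t$ and $R\ge1$. Since $\mathcal K$ is compact, we may assume that the forces converge in $L^2_{loc}$. Let $u$ be the limit solution given by Proposition A.2. The functional $\mathcal E_R$ is convex and continuous, so $\mathcal E_R(\mathbf u(t))\le CM^2R$. Thus $u$ is outgoing and $\mathbf u(0)\in\mathcal Y_M$.

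On $[-T,0]$, split $u_k-u$ into the free wave with data $\mathbf u_k(-T)-\mathbf u(-T)$ and a Duhamel term. The latter tends to zero in $\mathcal H$, because its source tends to zero locally in $L^1_tL^2_x$. Lemma 2.3 for the free wave gives
$$\limsup_k\mathcal E_R^0(\mathbf u_k(0)-\mathbf u(0))\le CM^2R^2/T .$$
Let $T\to\infty$. ∎

## 3. Control property for the coupling

Let $\Pi_N$ be the orthogonal projection of $\mathcal Z$ onto $\operatorname{span}\{e_1,\dots,e_N\}$. Given states $\mathbf u_0,\mathbf u_0'$ and a force $\zeta$ on $Q$, let $u$ solve (2.1) with data $\mathbf u_0$ and force $\zeta$. Let $v$ be the free wave with data $\mathbf u_0'-\mathbf u_0$. Our control is
$$\Phi(\mathbf u_0,\mathbf u_0',\zeta)=\Pi_N\big[1_{B_{R_0}}\big(g(u+v)-g(u)\big)\big].$$

**Theorem 3.1** (Stabilization along trajectories). *For every $M>0$ there are $R_0\ge3$ and $N$ with the following property. For every $M'\ge M$ there is $D>0$, and then for every integer $m\ge R_0+1$ there are $m'\in\mathbb N$ and $\delta_0\in(0,M]$, such that the statement below holds.*

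*Let $u,u'$ be outgoing solutions whose forces $f,f'$ are bounded in $\|\cdot\|_*$ by $M'$ on $\mathbb R$, by $\delta_0$ on $(-m',m)$, and by $M$ on $(m,\infty)$. If $n\ge m$ and*
$$f'_k=f_k+\Phi(\mathbf u(k),\mathbf u'(k),f_k)\qquad\text{for }m\le k<n, \tag{3.1}$$
*then for every $R\ge1$,*
$$\|\mathbf u'(n)-\mathbf u(n)\|_{\mathcal H_R}\le C_RD\,n^{2-p},$$
*where $C_R$ depends only on $R$ and $p$.*

It will matter that $N$ is independent of $M'$, and that $D$ is independent of $m$.

### 3.1. Scheme of proof

By Theorem 2.1,
$$u'-u=GF,\qquad F=f'-f-g(u')+g(u).$$
We bound $F$ one period at a time in the local norms $[F]_{k,x}=\|F\|_{L^2(I_k\times B(x,1))}$. The weights are of the type introduced by John [Jo]. With $\tau=(t-r)_+$ and $\kappa=(p-3)/2$, they are
$$\omega(t,x)=\frac{\langle\tau\rangle^{3-p}}{\langle r\rangle+\tau},\qquad\Psi(t,x)=\langle r\rangle^{1-p}\min\{\langle r\rangle,\langle\tau\rangle\}^\kappa\,\omega(t,x).$$
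A source of size $\Psi$ produces a wave of size $\omega$. That wave produces a new source of size $\langle r\rangle^{1-p}\omega$, which is much smaller than $\Psi$ when $r$ and $\tau$ are both large. The control deals with bounded $r$, and Theorem 2.1 with bounded $\tau$.

### 3.2. The echo of the past

Both weights change by a bounded factor under bounded displacements of $(t,x)$. Moreover,
$$\Psi\le\langle r\rangle^{-p},\qquad\Psi\ge c(R)\langle r\rangle^{-p}\ \text{ if }\tau\le R,\qquad\Psi\ge\langle r\rangle^{1-p}\langle t\rangle^{2-p}\ \text{ if }r\le t. \tag{3.2}$$

**Lemma 3.2.** *We have $G\Psi\le C\omega$. If $n\ge1$ and $[F]_{k,x}\le D\Psi(k,x)$ for all integers $k<n$ and all $x$, then $v=G(1_{t<n}F)$ satisfies*
$$[v]_{n,x}\le CD\,\omega(n,x),\qquad\sup_{n\le t\le n+1}\|\mathbf v(t)\|_{\mathcal H_R}\le C_RD\,n^{2-p}.$$

*Proof.* We first claim that
$$\int_0^\infty\langle r\rangle\Psi(s-r,r)\,dr\le C\langle s\rangle^{2-p},\qquad s\ge0. \tag{3.3}$$
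For $r\ge s/4$, use $\Psi\le\langle r\rangle^{-p}$. For $r\le s/4$ we have $\tau\ge s/2$, so the integrand is at most $C\langle s\rangle^{2-p}\langle r\rangle^{2-p+\kappa}$. As $2-p+\kappa<-1$, the claim follows.

For $t_0\le r_0$, (3.2) gives $G\Psi(t_0,x_0)\le C\langle r_0\rangle^{-1}=C\omega(t_0,x_0)$. For $t_0\ge r_0$, use (1.3) with the variable $s=t_0-\rho+r$, and then (3.3):
$$G\Psi(t_0,x_0)\le\frac C{r_0}\int_{t_0-r_0}^{t_0+r_0}\langle s\rangle^{2-p}ds\le C\omega(t_0,x_0).$$
Minkowski's inequality now gives $[v]_{n,x}\le CD\,G\Psi(n,x)\le CD\,\omega(n,x)$.

For the last bound, let $\tilde F$ be $1_{t<n}F$ cut off to the set $\big||y|-(n-t)\big|\le R+2$. By Huygens' principle, $v=G\tilde F$ on $(n-1,n+2)\times B_R$. On $I_{n-j}$, the function $\tilde F$ is supported in the shell $\big||y|-j\big|\le R+3$, which is covered by $C_Rj^2$ unit balls. By (3.3),
$$\|\tilde F\|_{L^1_tL^2_x}\le C_RD\sum_{j\ge1}j\,\Psi(n-j,j)\le C_RD\,n^{2-p}.$$
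The linear energy inequality and the embedding $\dot H^1\subset L^6$ finish the proof. ∎

### 3.3. Completing the proof of Theorem 3.1

By Lemma 3.2, it suffices to show that
$$[F]_{k,x}\le D\Psi(k,x)\qquad\text{for all }k<n,\ x\in\mathbb R^3. \tag{3.4}$$
In this proof an unmarked constant $C$ depends only on $p$ and $M$. The numbers $R_0$ and $N$ are fixed in Steps 3 and 4, independently of $M'$, $D$ and $m$.

*Step 1: preliminary bounds.* Given $\delta_0$, choose $m'\ge M'^2$ with $M'\langle m'\rangle^{-\delta}\le\delta_0$. By Theorem 2.1, the quantity $\langle x\rangle(|u|+|u'|)$ is at most

- $C(M')$ everywhere;
- $C$ in $\{|x|\le t\}$;
- $C\delta_0$ in $\{|x|\le t\le m\}$.

Lemma 2.3, started at time $-m'$, and (2.5) also give
$$\|\mathbf u(t)\|_{\mathcal H_R}+\|\mathbf u'(t)\|_{\mathcal H_R}\le C(M,R),\qquad t\ge0. \tag{3.5}$$

The first bound implies $|F|\le C(M')\langle x\rangle^{-p}$. By (3.2), we can fix $D=D(M',R_0)\ge1$ so that (3.4) holds whenever $k-|x|\le R_0$. The remaining pairs $(k,x)$ with $k<m$ form a bounded set, and their cylinders $I_k\times B(x,1)$ lie in $\{|y|\le t\le m\}$. So (3.4) holds for them if $\delta_0$ is small in terms of $m$.

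*Step 2: the inductive step.* Let $m\le j<n$, and assume (3.4) for $k<j$. Fix $x$ with $j-|x|>R_0$. For $t\ge j$, the function $v=G(1_{t<j}F)$ is the free wave with data $\mathbf u'(j)-\mathbf u(j)$, and
$$u'-u-v=G(1_{t>j}F).$$

The cylinder $\Omega=I_j\times B_{j-1}$ contains both $I_j\times B(x,2)$ and $I_j\times B_{R_0}$. Backward cones from its points, cut off at time $j$, lie in $\{|y|\le t\}$. Step 1 therefore gives
$$|u|+|u'|+|v|\le C\langle y\rangle^{-1}\quad\text{in }\Omega. \tag{3.6}$$

Put $h=g(u+v)-g(u)$. By (3.1), on $I_j\times\mathbb R^3$,
$$F=-H_1-H_2-\big(g(u')-g(u+v)\big),$$
$$H_1=1_{|y|>R_0}h,\qquad H_2=(1-\Pi_N)(1_{B_{R_0}}h).$$
Here $I_j\times\mathbb R^3$ is identified with $Q$. In $\Omega$ we thus have $|F|\le|H_1+H_2|+C|G(1_{t>j}F)|$. By Minkowski's inequality, $Y(t)=\|F(t)\|_{L^2(B(x,j+2-t))}$ satisfies
$$Y(t)\le\|(H_1+H_2)(t)\|_{L^2(B(x,2))}+C\int_j^tY(s)\,ds .$$
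Gronwall's lemma gives
$$[F]_{j,x}\le C\|H_1\|_{L^2(I_j\times B(x,2))}+C\|H_2\|_{L^2(I_j\times B(x,2))}. \tag{3.7}$$

*Step 3: the far field.* The first term in (3.7) vanishes unless $|x|>R_0-2$. In that case $\min\{\langle x\rangle,\langle j-|x|\rangle\}\ge R_0-1$. By (3.6) and Lemma 3.2, the term is at most
$$CD\langle x\rangle^{1-p}\omega(j,x)\le CR_0^{-\kappa}D\Psi(j,x).$$
Fix $R_0$ so that $CR_0^{-\kappa}\le1/2$.

*Step 4: the high modes.* On $I_j\times B_{R_0}$, write
$$\frac h{Dj^{2-p}}=\tilde v\int_0^1g'(u+sv)\,ds,\qquad\tilde v=\frac v{Dj^{2-p}} .$$
By (3.5) and (3.6), $u$ and $v$ are bounded in $H^1\cap L^\infty$ on this cylinder. By Lemma 3.2, $\tilde v$ is bounded in $H^1$. All these bounds depend only on $M$ and $R_0$.

By Rellich's theorem and dominated convergence, the functions $1_{B_{R_0}}h/(Dj^{2-p})$ therefore lie in a compact subset of $\mathcal Z$ that depends only on $M$ and $R_0$. On this set $\|(1-\Pi_N)\,\cdot\,\|_{\mathcal Z}\le\epsilon_N$, and $\epsilon_N\to0$ by (S1). By (3.2), the second term in (3.7) is at most
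$$C\epsilon_ND\langle x\rangle^{-4}j^{2-p}\le C\epsilon_ND\Psi(j,x).$$
Fix $N$ so that $C\epsilon_N\le1/2$. This proves (3.4) for $k=j$ and closes the induction. ∎

## 4. Polynomial mixing

From now on $R_0$ and $N$ are those of Theorem 3.1, the noise satisfies (1.2), and $M'\ge M$ is fixed. In Sections 4.1 and 4.2, constants may depend on $M'$ and on the noise.

### 4.1. Coupling on one period

The passage from a control to a coupling is due to Shirikyan [Sh]. We prove the version needed here.

**Lemma 4.1.** *For $\mathbf u_0,\mathbf u_0'\in\mathcal Y_{M'}$ there is a pair $(\zeta,\zeta')$, depending measurably on these states, such that $\zeta$ and $\zeta'$ both have the law of $\eta_0$ and*
$$\mathbb P\big(\zeta'\ne\zeta+\Phi(\mathbf u_0,\mathbf u_0',\zeta)\big)\le Cd,\qquad d=\|\mathbf u_0'-\mathbf u_0\|_{\mathcal H_{R_0+1}} .$$

*Proof.* We may assume that $d$ is small. Let $u$ and $v$ be as in the definition of $\Phi$. By Theorem 2.1 and Duhamel's formula, both are bounded on $Q$, uniformly in $\zeta\in\mathcal K$. Gronwall's lemma then shows that $\zeta\mapsto u$ is Lipschitz from $(\mathcal K,\|\cdot\|_*)$ to $L^\infty(Q)$. Also $\|v\|_{L^2((0,1)\times B_{R_0})}\le Cd$. Since $g\in C^2$, the map $\zeta\mapsto\Phi\in\mathcal Z$ has size and Lipschitz constant at most $Cd$.

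Use the same coordinates $\xi_j$, $j>N$, for $\zeta$ and $\zeta'$, and condition on them. Write
$$\Phi=\sum_{j\le N}b_j\Theta_j(\xi)e_j,\qquad\xi\in[-1,1]^N .$$
Extend $\Theta$ to $\mathbb R^N$ by composing it with the nearest-point projection onto the cube. Then $\sup|\Theta|+\operatorname{Lip}\Theta\le Cd$, so $I+\Theta$ is a bi-Lipschitz bijection of $\mathbb R^N$.

The density $\varrho=\varrho_1\otimes\dots\otimes\varrho_N$ is Lipschitz and compactly supported. The total variation distance between $\varrho\,d\xi$ and its image under $I+\Theta$ is
$$\frac12\int\big|\varrho(\xi)-\varrho(\xi+\Theta(\xi))\det(I+\nabla\Theta(\xi))\big|\,d\xi\le Cd .$$
Take a measurable maximal coupling $(\xi',\hat\xi)$ of these two laws [KS, Section 1.2], and put $\xi=(I+\Theta)^{-1}\hat\xi$. Use $\xi$ and $\xi'$ as the first $N$ coordinates of $\zeta$ and $\zeta'$. ∎

### 4.2. Proof of the Main Theorem

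**Coupling of trajectories.** Let $\mathbf u(0),\mathbf u'(0)\in\mathcal Y_{M'}$, and regard them as states of outgoing solutions. We construct the two noises in successive cycles. The integer $m$ is chosen below, and $m',\delta_0$ are then given by Theorem 3.1.

A cycle begins with a waiting phase, in which both solutions receive the same fresh noise. This phase ends once it has produced $m'+m$ consecutive blocks with $\|\eta_k\|_*\le\delta_0$. Such a block has positive probability, by (1.2) and $\varrho_j(0)>0$. The duration $\mathsf T$ of the phase is therefore independent of the past and has an exponential tail.

Next we apply Lemma 4.1 period after period. The cycle ends with the first period on which (3.1) fails, and a new cycle then begins. Conditionally on the past, each block of either noise has the law of $\eta_0$. So both solutions have the correct law.

Translate time so that the waiting phase ends at $m$, and apply Theorem 3.1. After $k\ge0$ successful periods, the distance in $\mathcal H_R$ is at most $C_RD(m+k)^{2-p}$. By Lemma 4.1, the next period fails with conditional probability at most $C_1(m+k)^{2-p}$, where $C_1$ is independent of $m$. Since $p>3$, we can fix $m$ with
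$$\sum_{k\ge0}C_1(m+k)^{2-p}\le\tfrac12 .$$

**Renewal estimate.** We use twice that the convolution of two sequences of size $O(\langle i\rangle^{2-p})$ has the same size. Given the past, a cycle has length $i$ with probability at most
$$\pi_i=\sum_{l+k+1=i}\mathbb P(\mathsf T=l)\,C_1(m+k)^{2-p}.$$
Thus $\sum_i\pi_i\le1/2$ and $\pi_i\le Ci^{2-p}$. If $l$ cycles have total length $j$, one of them has length at least $j/l$. So a cycle begins at time $j\ge1$ with probability at most
$$\sum_{l\ge1}(\pi^{*l})_j\le C\sum_{l\ge1}l\,2^{1-l}(j/l)^{2-p}\le Cj^{2-p}.$$

Let $d_n=1\wedge\|\mathbf u'(n)-\mathbf u(n)\|_{\mathcal H_R}$, and suppose that a cycle begins at time $j\le n$. The conditional expectation of $d_n$ on the event that this cycle has not ended by time $n$ is at most
$$\mathbb P(\mathsf T>n-j)+C\sum_{l\le n-j}\mathbb P(\mathsf T=l)(m+n-j-l)^{2-p}\le C\langle n-j\rangle^{2-p}.$$
Summing over $j$ gives $\mathbb E\,d_n\le Cn^{2-p}$. Hence, uniformly for initial states in $\mathcal Y_{M'}$,
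$$\|\mathscr D(\mathbf u(n))-\mathscr D(\mathbf u'(n))\|_R^*\le Cn^{2-p}. \tag{4.1}$$

**Existence and rate.** Let $\mathcal A$ be the closure in $\mathcal H$ of the set of states reached from $0$ at integer times by admissible forces. Extend the corresponding solutions by zero to the past, and apply Proposition 2.2 to their translates. This shows that $\mathcal A$ is compact and contained in $\mathcal Y_M$. It is invariant by continuity of the flow. The Krylov–Bogolyubov theorem gives an invariant measure $\mu$ on $\mathcal A$. Integrating (4.1) in $\mathbf u'(0)$ with respect to $\mu$ proves assertion 2.

**General data and uniqueness.** Let $P_k$ be the Markov semigroup, and let $\phi$ be bounded and Lipschitz on some $\mathcal H_R$. Then $P_k\phi$ is continuous on $\mathcal H$, and $|P_k\phi-\mu(\phi)|\le Ck^{2-p}$ on $\mathcal Y_M$.

Let $\mathbf u(0)\in\mathcal X$. Apply Proposition 2.2 to the translates $u(n+\cdot)$, with $T=n$. Almost surely, $\{\mathbf u(n)\}$ is precompact in $\mathcal H$ and all its limit points as $n\to\infty$ lie in $\mathcal Y_M$. By Fatou's lemma,
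$$\limsup_{n\to\infty}|\mathbb E\phi(\mathbf u(n+k))-\mu(\phi)|\le\mathbb E\limsup_{n\to\infty}|P_k\phi(\mathbf u(n))-\mu(\phi)|\le Ck^{2-p}.$$
Since $k$ is arbitrary, $\mathbb E\phi(\mathbf u(n))\to\mu(\phi)$. Such functions $\phi$ determine weak convergence on $\mathcal H$. Finally, if $\mu'$ is invariant and $\mu'(\mathcal X)=1$, dominated convergence gives $\mu'(\phi)=\mu'(P_n\phi)\to\mu(\phi)$. So $\mu'=\mu$, which proves assertion 1. ∎

### 4.3. Optimality of the rate

Choose profiles with bounded supports and with $e_1=1_{B_1}(x)$. Let $M=2\|e_1\|_*$, let $N$ be the corresponding integer, and let $B_{R_1}$ contain the spatial supports of $e_1,\dots,e_N$. For small $b,\epsilon>0$, choose the noise so that
$$b_1=b,\qquad\mathbb E|1-\xi_1^n|\le\epsilon,\qquad\sum_{j\ge2}b_j\|e_j\|_*\le b\epsilon,$$
with $b_j\ne0$ exactly for $j\le N$. Then (1.2) holds. The constants below are independent of $b$, $\epsilon$ and $T$.

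Extend the i.i.d. sequence $\eta_n$ to $n\in\mathbb Z$. Let $u$ and $\bar u$ start from zero at the times $0$ and $-T$ respectively, where $T\in\mathbb N$, and extend both by zero to the past. Theorem 2.1 gives $|u|+|\bar u|\le Cb\langle x\rangle^{-1}$.

Write $g(\bar u)-g(u)=F_1+F_2$, where $F_1$ is the part in $\{t-r\le R_1\}$. By Huygens' principle,
$$u-\bar u=GF_1+GF_2\qquad\text{in }\Gamma=\{t-r>R_1\}.$$
We have $|F_1|\le Cb^p\Psi$ and $|F_2|\le Cb^{p-1}\langle r\rangle^{1-p}|u-\bar u|1_\Gamma$. The supremum $Y$ of $|u-\bar u|/\omega$ over $\Gamma\cap\{t\le t_*\}$ is finite, and Lemma 3.2 gives $Y\le Cb^p+Cb^{p-1}Y$. For small $b$ it follows that $Y\le Cb^p$ for every $t_*$. Hence
$$|GF_2|\le Cb^{2p-1}\omega. \tag{4.2}$$

Consider the region $-T+R_1\le t-r<-R_1$, $r\ge1$. There $u=0$ and $\bar u=G\eta+O(b^p/r)$. Since $G1_{B_1}=1/(3r)$, we get $\mathbb E|\bar u-b/(3r)|\le C(b\epsilon+b^p)/r$. So, for small $b$ and $\epsilon$,
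$$\mathbb EF_1=\mathbb E\,g(\bar u)\ge\big(3^{-p}-C\epsilon-Cb^{p-1}\big)b^pr^{-p}\ge cb^pr^{-p}. \tag{4.3}$$

Now take a vertex with $|x_0|\le1$ and $t_0$ large, and let $T\ge2t_0$. On its cone, $t-r=t_0-2r+O(1)$. The part $|t-r|\le R_1$ contributes $O(t_0^{1-p})$ to $GF_1$, and the part $t-r<-T+R_1$ contributes $O(T^{2-p})$. Between these two parts (4.3) holds, in particular on the shell $t_0\le r\le5t_0/4$. Together with (4.2), this gives
$$\mathbb E(u-\bar u)(t_0,x_0)\ge(cb^p-Cb^{2p-1})t_0^{2-p}-Ct_0^{1-p}-CT^{2-p}.$$

Fix $b$ so small that the first coefficient is positive. Integrate over $x_0\in B_1$, and use continuity in time to set $t_0=n$. The state $\bar{\mathbf u}(n)$ has the law of $\mathbf u(n+T)$, which converges to $\mu$ as $T\to\infty$. The observable $\int_{B_1}u\,dx$ is Lipschitz on $\mathcal H_1$ and bounded on $\mathcal A$, so a truncation of it is an admissible test function. We conclude that $\|\mathscr D(\mathbf u(n))-\mu\|_1^*\ge c'n^{2-p}$ for some $c'>0$ and all large $n$. This completes the proof of the Main Theorem. ∎

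## Appendix A. Global well-posedness

The following is the classical energy-subcritical theory [Jör, GV, SS], localized by finite speed of propagation.

**Proposition A.1.** *For data in $\mathcal H$ and $f\in L^2_{loc}(\mathbb R^{1+3})$, equation (2.1) has a unique solution with $\mathbf u\in C(\mathbb R;\mathcal H)$ and $u$ locally in $L^5_tL^{10}_x$. It propagates with speed at most one. In these local norms, the solution map is continuous and bounded on bounded sets. Smooth data and forces give $C^2$ solutions.*

**Proposition A.2.** *Let $u_k$ be solutions with $\mathbf u_k(0)$ bounded in $\mathcal H$ and forces $f^k\to f$ in $L^2_{loc}$. There are a subsequence and a solution $u$ with force $f$ such that $\mathbf u_k(t)\rightharpoonup\mathbf u(t)$ in $\mathcal H$ for every $t$, and $g(u_k)\to g(u)$ locally in $L^1_tL^2_x$.*

*Proof.* By Proposition A.1 and Rellich's theorem, we may assume that the data converge weakly and that $u_k\to u$ in $L^2_{loc}$. The sequence is locally bounded in $L^5_tL^{10}_x$. Since $p<5$, interpolation gives local convergence in $L^p_tL^{2p}_x$, and hence the convergence of $g(u_k)$. Now pass to the limit in Duhamel's formula. ∎
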